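\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbb C}\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}\newcommand{\cP}{\mathcal P}
\newcommand{\pol}{\delta^{O(1)}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\fix}{fix}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
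\numberwithin{equation}{section}

\title{Large Galois orbits outside a sparse set\\ for curves in Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 2018, Daw and Ren showed that the Zilber--Pink conjecture for a curve in a Shimura variety follows from certain arithmetic conjectures, the principal one being a polynomial lower bound for Galois orbits. That bound is known only in particular cases. We prove that it holds outside a sparse set of points for every curve over a number field in every Shimura variety: the number of points of degree at most $D$ that are not Hodge generic is bounded by a power of $D$. The same bound holds for the Noether--Lefschetz fibres, and more generally the $\ell$-adically exceptional fibres, of any smooth projective family over a curve. No degeneration is assumed. The proof applies Vojta's method to the traces of these points in an $\ell$-adic tower of curves.
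\end{abstract}

\tableofcontents

\section{Introduction}

The Zilber--Pink conjecture predicts that a Hodge generic curve in a Shimura variety has only finitely many points on special subvarieties of codimension at least $2$. Extending work of Habegger and Pila \cite{HP16}, Daw and Ren \cite[Theorem 14.2]{DR} deduced this from two arithmetic statements. One bounds the heights of parameters for special subvarieties. The other is the following. We write $\langle P\rangle$ for the smallest special subvariety containing $P$ and $\Delta(\langle P\rangle)$ for its complexity \cite[Definition 10.2]{DR}.

\begin{conjecture}[large Galois orbits, cf.\ \cite{DR}, Conjecture 11.1]\label{LGO}
Let $V$ be an irreducible curve in a Shimura variety, defined over a number field $k$. There exist $c,\kappa>0$ such that every optimal point $P$ of $V$ satisfies
\[
[k(P):k]\ge c\,\Delta(\langle P\rangle)^{\kappa}.
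\]
\end{conjecture}

Here $P$ is optimal if $\langle P\rangle$ has codimension at least $2$ in $\langle V\rangle$. The same inequality can be asked of all {\bf non-generic} points of $V$, meaning those with $\langle P\rangle\ne\langle V\rangle$.

Habegger and Pila proved such a bound for asymmetric curves in $Y(1)^n$ \cite{HP12}. Daw and Orr \cite{DO21,DO22}, and then others, obtained it for various curves meeting the boundary, by Andr\'e's method of G-functions. Urbanik \cite{Ur} extended the underlying height bounds to certain fibres of general degenerating families. Very recently, the boundary condition was removed for $E\times\mathrm{CM}$ points and quaternionic points in $\mathcal A_2$ \cite{OA1,OA2}, and, by Papas, for curves in $Y(1)^3$ \cite{Pa}. Each of these results needs a special feature of the curve or of the special subvarieties. For an arbitrary curve, Cadoret and Tamagawa \cite{CT} proved that the non-generic points of bounded degree are finite in number. Their argument ends with Faltings's theorem on subvarieties of abelian varieties and gives no polynomial bound.

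Conjecture \ref{LGO}, combined with the height conjecture of \cite{DR}, implies that the number of optimal points of degree at most $D$ grows at most polynomially in $D$. We prove this unconditionally, and for all non-generic points.

\begin{theorem}\label{shimura}
Let $V$ be an irreducible curve in a Shimura variety, defined over a number field $k$. There exists $c>0$ such that, for every $D\ge2$,
\[
\#\{P\in V(\bar k):\ \langle P\rangle\neq\langle V\rangle,\ [k(P):k]\le D\}\le D^{c}.
\]
\end{theorem}

The Shimura variety need not be of abelian type, and $V$ may be complete. The special points of $Y(1)$ show that a power of $D$ is the correct order of growth. Taking $D=\max\{2,B^{\epsilon/c}\}$, we obtain Conjecture \ref{LGO} up to a sparse set.

\begin{corollary}
For every $\epsilon>0$ and $B\ge1$, all but $O(B^\epsilon)$ of the non-generic points $P$ of $V$ with $\Delta(\langle P\rangle)\le B$ satisfy $[k(P):k]\ge\Delta(\langle P\rangle)^{\epsilon/c}$.
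\end{corollary}

We cannot remove the sparse set. In particular, we prove neither Conjecture \ref{LGO} itself nor a new case of the Zilber--Pink conjecture.

Theorem \ref{shimura} is a case of a statement about local systems. Let $C$ be a smooth geometrically connected curve over a number field $k\subset\CC$, and let $\rho:\pi_1(C)\to\GL_N(\QQ_\ell)$ be a continuous representation with image $\Pi$. A point $s\in C(\bar k)$ gives a representation $\rho_s$ of $\Gal(\bar k/k(s))$, with image $\Pi_s\subseteq\Pi$. We call $s$ {\bf exceptional} if $\Pi_s$ is not open in $\Pi$.

\begin{theorem}\label{main}
Assume that
\begin{itemize}
\item[\rm(A1)] the restriction of $\rho$ to $\pi_1(C(\CC))$ is the monodromy representation of a polarizable integral variation of Hodge structure, tensored with $\QQ_\ell$, and
\item[\rm(A2)] some $\rho_s$ is unramified outside a finite set of places.
\end{itemize}
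Then there exists $c>0$ such that, for every $D\geq2$, at most $D^c$ exceptional points of $C$ have degree at most $D$ over $k$.
\end{theorem}

Both hypotheses hold for the cohomology of a smooth projective family. We obtain, for example, the following.

\begin{corollary}\label{picard}
Let $\mathcal Y\to C$ be smooth and projective. There exists $c>0$ such that, for every $D\ge2$, the geometric Picard number of $\mathcal Y_s$ exceeds that of the generic fibre for at most $D^c$ points $s$ of degree at most $D$.
\end{corollary}

We now describe the proof. As in \cite{CT}, exceptional points lift, without changing their fields, to covers $X$ of $C$ of large genus $g$. We arrange that $g$ is a power of $D$. Since the covers lie in a pro-$\ell$ tower, their Mordell--Weil ranks are $O(Dg)$. To a point we attach the sum of its conjugates in the Jacobian. The first task is to show that this vector is long when the point has large height. This follows from a bound for the intersection of curves in $X\times X$ with the diagonal, valid for any variation of Hodge structure (Sections \ref{sec:diag} and \ref{sec:orbits}). The second task is to show that these vectors are so nearly orthogonal that only polynomially many of them fit in the Mordell--Weil space. For points of comparable height this is Mumford's inequality \cite{Mu}. For points of very different heights, Vojta's inequality \cite{Vo} gives only an exponential count, and we replace it with an inequality for many points (Section \ref{sec:vojta}). Points of small height are counted on a second, larger cover.

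Several ideas are borrowed. Section \ref{sec:diag} is modelled on the volume estimates of Hwang and To \cite{HT} and their use by Bakker and Tsimerman \cite{BT}. Lemma \ref{fixed} is close to results of Finis and Lapid \cite{FL}. Section \ref{sec:vojta} follows the pattern of Faltings \cite{Fa}, with admissible metrics as in the work of Yu, Yuan, and Zhou \cite{YYZ}. The use of a determinant method on large \'etale covers, in Section \ref{sec:small}, is due to Ellenberg, Lawrence, and Venkatesh \cite{ELV}.

\paragraph{Conventions}
\begin{itemize}
\item Implied constants, including those in exponents $O(1)$, and the constants $c_1,c_2,\dots$ depend only on $(C,\rho)$ and on choices made once for this pair.
\item Heights and arithmetic degrees are absolute and logarithmic. A sum $\sum_v$ runs over the places of a sufficiently large number field, with the usual weights, so that the archimedean places have total weight $1$.
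\item We put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise.
\item On a product of curves, subscripts denote pullbacks from the factors. From now on, $\Delta$ is the diagonal. We normalize $dd^c$ so that $dd^c\log|z|^2$ is the Dirac mass.
\end{itemize}

\section{Non-generic and exceptional points}\label{sec:red}

We first deduce the applications, and then put $(C,\rho)$ in a convenient form.

\begin{proof}[Proof that Theorem \ref{main} implies Theorem \ref{shimura}]
Finite morphisms over number fields change degrees and cardinalities by bounded factors. We may therefore assume that $V$ is Hodge generic, that the group $\mathbf G$ of the Shimura datum is adjoint and is the generic Mumford--Tate group, and that the level is neat. Let $C$ be the smooth locus of $V$, and let $\rho$ come from the adjoint representation and the canonical model. Then (A1) holds by construction, and (A2) is part of \cite[Theorem 1.2]{LZ}.

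Let $\mathbf M$ be the Mumford--Tate group of $s\in C(\bar k)$. By functoriality of canonical models, an open subgroup of $\Pi_s$ lies in $\mathbf M(\QQ_\ell)$ (see \cite[\S2]{UY}). If $s$ is not exceptional, it follows that $\mathbf M$ contains the connected algebraic monodromy group $\mathbf N$ of $C$, which is normal in $\mathbf G$ \cite{An}. The image of $V$ in the Shimura variety of $\mathbf G/\mathbf N$ is a single Hodge generic point. So $\mathbf M$ also surjects on to $\mathbf G/\mathbf N$, and $\mathbf M=\mathbf G$.
\end{proof}

\begin{proof}[Proof that Theorem \ref{main} implies Corollary \ref{picard}]
Take for $\rho$ the representation on $H^2(\mathcal Y_{\bar s},\QQ_\ell(1))$. A divisor class on $\mathcal Y_{\bar s}$ is fixed by an open subgroup of $\Pi_s$. If $s$ is not exceptional, the class has finite monodromy orbit. By the theorem of the fixed part and the Lefschetz $(1,1)$ theorem, a multiple of it comes from the geometric generic fibre.
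\end{proof}

Let $\Lambda\subseteq\Pi$ be the image of $\pi_1(C(\CC))$. Its closure $G$ is the image of the geometric fundamental group. The Lie algebra $\fg$ of the Zariski closure of $\Lambda$ over $\QQ$ is semisimple, by a theorem of Deligne (see \cite{An}). Let $\fg_1,\dots,\fg_f$ be its $\QQ$-simple ideals. If $f=0$ there are no exceptional points, so we assume $f\ge1$.

The Lie algebra of $G$ is an ideal of $\fg\otimes\QQ_\ell$. It omits no simple factor, since $\Lambda$ is Zariski dense. It is thus equal to $\fg\otimes\QQ_\ell$ and, being a semisimple ideal, it is a direct factor of the Lie algebra of $\Pi$. We are free to replace $C$ by a finite \'etale cover and $k$ by a finite extension. So we may assume that
\begin{equation}\label{product}
\Pi=G\times Z,\qquad G=G_1\times\dots\times G_f,
\end{equation}
where $Z$ is a uniform pro-$\ell$ group and $G_i=\exp L_i$ for a lattice $L_i\subset\fg_i\otimes\QQ_\ell$ with $[L_i,L_i]\subseteq\ell^2L_i$. For these groups, we write $\Pi(a)$, $G(a)$, $G_i(a)$ for the subgroups of $\ell^a$-th powers. We refer to \cite{DDMS} for uniform groups. Note that a subgroup of index $\ell^a$ in a pro-$\ell$ group contains all $\ell^a$-th powers.

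The group $G$ acts faithfully on $\fg\otimes\QQ_\ell$, and no non-trivial root of unity occurs as an eigenvalue. For a non-empty set $I$ of indices, we define $\fg_I$ and $G_I$ in the obvious way and write $\Lambda_I$ for the projection of $\Lambda$ to $G_I$. By \cite{An}, $\fg_I$ underlies a polarizable integral variation of Hodge structure with monodromy group $\Lambda_I$.

\begin{definition}
Consider a curve $C$ with a surjection $\rho:\pi_1(C)\to\Pi$ satisfying (A2), with $\Pi$ as in \eqref{product} and with $\fg$ underlying a variation as above. We say that $(C,\rho)$ is {\bf reduced} if
\begin{itemize}
\item the smooth compactification of $C$ has genus at least $2$,
\item the local monodromy at each puncture is non-trivial (hence unipotent of infinite order), and
\item the period map of $\fg$ on the universal cover of $C(\CC)$ is locally injective.
\end{itemize}
\end{definition}

\begin{lemma}\label{reduced}
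After replacing $C$ by a further finite \'etale cover and enlarging $k$, the following holds. For each non-empty $I$, there exist a reduced pair $(C_I,\rho_I)$ and a non-constant morphism $C\to C_I$ such that the pullback of $\rho_I$ is the composite $\pi_1(C)\to\Pi\to G_I\times Z$.
\end{lemma}

\begin{proof}
Let $C^+$ be obtained from $C$ by filling in the punctures whose monodromy in $\Lambda_I$ is trivial. The period map $C^+\to\Lambda_I\backslash\mathcal D$ of $\fg_I$ is non-constant and proper \cite[\S9]{Gr}. The normalization $C'$ of its image is finitely covered by $C^+$, so it is an algebraic curve. It is hyperbolic because it carries a non-constant variation. Let $C_I\to C'$ be the finite \'etale cover corresponding to the image of $\pi_1(C(\CC))$. The second condition of the definition holds by the choice of $C^+$. The third holds because the normalization of a curve is locally injective.

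If we replace $\Pi$ by $\Pi(a)$, the new $C_I$ is \'etale over the old $C'$. Its degree, and its ramification indices at all punctures, tend to infinity with $a$. So its genus is at least $2$ for large $a$. By the theorem of de Franchis, $C\to C_I$ is then defined over a number field. Finally, $\pi_1(C)\to\pi_1(C_I)$ is surjective, and its kernel is the closure of the corresponding topological kernel. That kernel has trivial image in $G_I\times Z$.
\end{proof}

\section{Curves near the diagonal}\label{sec:diag}

In this section $(C,\rho)$ is reduced. An open subgroup $H\subseteq\Pi$ defines a connected finite \'etale cover $X^\circ\to C$, whose smooth compactification we denote by $X=X_H$. We regard it as a curve over its field of constants $k_H$. Its geometric degree over $C$ is
\[
\delta=[G:U],\qquad\text{where } U=H\cap G,
\]
and its genus $g$ satisfies $\delta<g\ll\delta$. We write $\omega$ for its canonical class. For $\gamma\in\Lambda$, let $\fix_U(\gamma)$ be the proportion of the cosets in $G/U$ that are fixed by $\gamma$. Let $\|\gamma\|$ be the Hilbert--Schmidt norm of $\Ad\gamma$ for the Hodge metric at a base point.

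\begin{definition}
Let $M\geq2$ be an integer. We say that $X$ is {\bf $M$-separated} if $\delta\ge M$ and $\omega_1+\omega_2-M\Delta$ is nef on $X\times X$.
\end{definition}

\begin{proposition}\label{nef}
There exists $c_1$ with the following property. If $\fix_U(\gamma)\le M^{-c_1}$ for every $\gamma\in\Lambda\setminus\{1\}$ with $\|\gamma\|\le M^{c_1}$, then $\omega_1+\omega_2-M\Delta$ is nef.
\end{proposition}

The proof uses a plurisubharmonic function built from the Hodge metric. Let $\widetilde C\to C(\CC)$ be the Galois cover with group $\Lambda$, with its hyperbolic metric and area form $\nu$. It has no cusps, so its injectivity radius is bounded below. Two points $x,y\in\widetilde C$ give two Hodge structures on $\fg$, and hence one on the space of linear maps from the first to the second. The identity map $v$ is a flat section of the resulting variation on $\widetilde C\times\widetilde C$. Let $v_p$ be its component of type $(p,-p)$, and put
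\[
\phi=\sum_p\|v_p\|^2,\qquad\tau=\sum_{p\ne0}\|v_p\|^2 .
\]
These functions are invariant under the diagonal action of $\Lambda$, and $\tau$ vanishes exactly when the two Hodge structures agree.

\begin{lemma}\label{hodge}
\begin{enumerate}
\item[\rm(1)] We have $\phi(x,y)=\phi(y,x)$ and $\phi(x,z)\le\phi(x,y)\phi(y,z)$. The norms of $d\phi$, $d\tau$ and $dd^c\phi$ are $O(\phi)$.
\item[\rm(2)] The function $\tau$ is plurisubharmonic, and so is $-\phi^{-a}$ for some $0<a\le1/2$.
\item[\rm(3)] For every sufficiently small $r>0$, the function $\tau$ has a positive lower bound on $\{\dist(x,y)=r\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), symmetry comes from the polarization, and the Hilbert--Schmidt norm is submultiplicative. Now restrict to a holomorphic disc with coordinate $z$, and let $\theta$ be the Higgs field evaluated on $\partial_z$. For the Chern connection $\nabla$, flatness of $v$ gives $\nabla_zv_p=-\theta v_{p+1}$ and $\nabla_{\bar z}v_p=-\theta^*v_{p-1}$. Put
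\[
a_p=\langle\theta v_{p+1},v_p\rangle,\qquad b_p=\|\theta v_{p+1}\|^2+\|\theta^*v_p\|^2.
\]
Since $\theta$ is holomorphic, $\partial_{\bar z}a_p=-b_p$. Hence
\[
\partial_z\|v_p\|^2=-a_p-a_{p-1},\qquad\partial_z\partial_{\bar z}\|v_p\|^2=b_p+b_{p-1}\ge0.
\]
So $\tau$ is plurisubharmonic. The Higgs field is bounded in the hyperbolic metric, by the Schwarz lemma for period maps \cite{Gr}, and this gives the rest of (1). Next,
\[
|a_p|^2\le\|\theta v_{p+1}\|\,\|v_p\|\cdot\|\theta^*v_p\|\,\|v_{p+1}\|\le\tfrac12b_p\|v_p\|\,\|v_{p+1}\|.
\]
By Cauchy--Schwarz,
\[
|\partial_z\phi|^2\le\partial_z\partial_{\bar z}\phi\cdot\sum_p\|v_p\|\,\|v_{p+1}\|\le\frac{\phi\,\partial_z\partial_{\bar z}\phi}{1+a}
\]
for some $a>0$, because $p$ ranges over a fixed finite set. This proves (2).

Over a compact subset of $C(\CC)$, (3) follows from local injectivity. Near a puncture, the norm of the Higgs field in the hyperbolic metric is also bounded below, by the $\mathrm{SL}_2$-orbit theorem \cite{Sc}, because the local monodromy is non-trivial and unipotent. Restrict the period map to hyperbolic unit discs near the puncture, and translate the images of their centres to one point of $\mathcal D$. We obtain a normal family whose derivatives at the centre are bounded below. Its members and their limits are injective on a disc of fixed radius, and (3) follows.
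\end{proof}

\begin{lemma}\label{potential}
There exists a $\Lambda$-invariant plurisubharmonic function $\Psi$ on $\widetilde C\times\widetilde C$ with the following properties. In a tube of fixed radius about the diagonal, it differs by a constant from $u=\log\sinh^2(\dist/2)$. Outside this tube, it is bounded and has bounded gradient. Where $\phi$ is large, it is a constant multiple of $-\phi^{-a}$.
\end{lemma}

\begin{proof}
In the unit disc, $u=\log|z-w|^2-\log(1-|z|^2)-\log(1-|w|^2)$, which is plurisubharmonic. Fix a small $r$ and $\eta>0$ with $\tau\ge\eta$ on $\{\dist=r\}$. Choose $r'<r$ with $\tau\le\eta/2$ on $\{\dist=r'\}$. For suitable $A>0$ and $B$, the function $A\tau-B$ is less than $u$ where $\dist=r'$ and greater than $u$ where $\dist=r$. Let $\Psi'$ be $u$ for $\dist\le r'$, the maximum of the two functions for $r'\le\dist\le r$, and $A\tau-B$ elsewhere. It is plurisubharmonic.

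Let $N_0$ exceed the supremum of $\phi$ on $\{\dist\le r\}$. Then $\Psi'$ is bounded on $\{N_0\le\phi\le2N_0\}$. For suitable $A'>0$ and $B'$, the function $B'-A'\phi^{-a}$ is less than $\Psi'$ where $\phi=N_0$ and greater where $\phi=2N_0$. Glue in the same way and subtract $B'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nef}]
Let $R$ be a large power of $M$. Fix a smooth function $\beta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and put $\Psi_R=\beta(\phi/R)\Psi$. By Lemma \ref{hodge} (1),
\begin{equation}\label{slow}
dd^c\Psi_R\ge[\Delta]-O(R^{-a})(\nu_1+\nu_2).
\end{equation}

The horocyclic neighbourhoods of area $1$ of the cusps of $X^\circ$ are disjoint and mutually isometric. Outside them, the injectivity radius is bounded below independently of $X$. Modify $\nu$ inside each of them, according to one fixed model, to obtain a smooth area form on $X$, again denoted $\nu$. Using a fixed model near each cusp once more, we obtain a function $\Phi_0$ on $X\times X$ with the following properties. It is supported within bounded distance of $\Delta$. It equals $\beta(2\dist/r)u$, for a fixed small $r$, when $x$ is outside the cusp neighbourhoods. The form $dd^c\Phi_0-[\Delta]$ is smooth and is $O(\nu_1+\nu_2)$.

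Call $x\in X^\circ$ {\bf thick} if its image in $C$ is within distance $\log R$ of the base point and $\phi(\tilde x,\gamma\tilde x)>R^3$ for all $\gamma\ne1$ in $\Lambda\cap U$, where $\tilde x$ is a lift of $x$. Let $\mathcal B$ be the set of points of $X$ within a suitable bounded distance of a point that is not thick. We claim that, for large $c_1$,
\begin{equation}\label{thin}
\nu(\mathcal B)\ll\delta/R.
\end{equation}
Indeed, the complement in $C$ of the ball of radius $\log R-O(1)$ has area $O(1/R)$. Let $\tilde y$ be within distance $\log R$ of the base point of $\widetilde C$. By Lemma \ref{hodge} (1), any $\gamma$ with $\phi(\tilde y,\gamma\tilde y)\ll R^3$ has $\|\gamma\|\le R^{O(1)}$. There are $R^{O(1)}$ such $\gamma$, as $\Lambda$ preserves a lattice. The proportion of the corresponding fibre of $X^\circ\to C$ that lies in $\mathcal B$ is at most the sum of $\fix_U(\gamma)$ over these $\gamma\ne1$. This is at most $1/R$ if $c_1$ is large, which proves the claim.

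For $x$ thick, put $\Phi_1(x,y)=\sum_{\gamma\in\Lambda\cap U}\Psi_R(\tilde x,\gamma\tilde y)$. By submultiplicativity of $\phi$, at most one term is non-zero. For the same reason, all terms vanish if $y$ is in a cusp neighbourhood, since a non-trivial element of $\Lambda\cap U$ then moves $\tilde y$ by a bounded distance. In particular $x$ is not in a cusp neighbourhood. Therefore $\Phi_1$ satisfies \eqref{slow}, and $\Phi_1-\Phi_0$ and its gradient are $O(1)$.

Choose a smooth function $\chi:X\to[0,1]$, supported on thick points and equal to $1$ outside $\mathcal B$, whose first two derivatives are $O(1)$. Put $\Phi=\Phi_0+\chi(x)(\Phi_1-\Phi_0)$. Then $dd^c\Phi$ is $(1-\chi)dd^c\Phi_0+\chi\,dd^c\Phi_1$, plus bounded terms containing a derivative of $\chi(x)$. These terms are supported on $x\in\mathcal B$ and have no $dy\wedge d\bar y$ component. By the inequality of arithmetic and geometric means, they are $O(R^{1/2}1_{\mathcal B}(x)\nu_1+R^{-1/2}\nu_2)$. After enlarging $\mathcal B$ by a bounded distance, we get
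\[
dd^c\Phi\ge[\Delta]-O(R^{-a})(\nu_1+\nu_2)-O(R^{1/2})\big(1_{\mathcal B}(x)\nu_1+1_{\mathcal B}(y)\nu_2\big).
\]
The same computation is valid on the normalization of any irreducible curve $\Gamma\ne\Delta$ in $X\times X$. Let $e_1,e_2$ be the degrees of its projections. Integrating, and using \eqref{thin},
\[
\Gamma\cdot\Delta\ll R^{-a}\delta(e_1+e_2)\le R^{-a}\,\Gamma\cdot(\omega_1+\omega_2).
\]
This suffices when $R$ is a large enough power of $M$. The case $\Gamma=\Delta$ is clear, as $\Delta^2<0$.
\end{proof}

\section{Lifting exceptional points}\label{sec:lift}

In this section we show that exceptional points lift to a small number of separated covers, and we bound the Mordell--Weil ranks of the covers.

\begin{lemma}\label{fixed}
There exists $c_2$ with the following property. Let $U\subseteq G$ be open, let $\gamma\in\Lambda\setminus\{1\}$, and suppose that $\mu=\fix_U(\gamma)>0$. Then $U$ contains $G_i(a)$ for some $i$ and some $a$ with $\ell^a\le(2\|\gamma\|/\mu)^{c_2}$.
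\end{lemma}

\begin{proof}
Let $J$ be the set of $i$ such that $\gamma$ has non-trivial component in $G_i$. Put $L=\bigoplus_{i\in J}L_i$ and $Y=\log\gamma\in L$. Since $\Ad\gamma$ is rational, it acts non-trivially on every simple ideal of $\fg_J\otimes\QQ_\ell$. These ideals are defined over a fixed number field. By Liouville's inequality, the component of $Y$ in each of them has $\ell$-adic norm at least $(2\|\gamma\|)^{-O(1)}$.

Let $\lambda:L\to\ZZ_\ell$ be linear and surjective, and put $F(x)=\lambda(\Ad(x)Y)$ for $x\in G$. The simple ideals are irreducible and pairwise non-isomorphic representations of $G$, so $\sup|F|\ge(2\|\gamma\|)^{-O(1)}$. The functions $F$ lie in a fixed finite dimensional space of analytic functions on $G$, and no non-zero member of it vanishes on an open set. By \cite[Theorem 4.3]{KT} and compactness, there is $\alpha>0$ such that $\{|F|\le\epsilon\sup|F|\}$ has measure $O(\epsilon^\alpha)$, uniformly in $F$ and $\epsilon$.

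The set of $x$ with $x\gamma x^{-1}\in U$ has measure $\mu$. It therefore contains a point at which $|F|\ge\ell^{-b}$, where $\ell^b\le(2\|\gamma\|/\mu)^{O(1)}$. As this holds for every $\lambda$, there are $Y_1,\dots,Y_p\in L$ with $\exp Y_i\in U$ whose span contains $\ell^bL$. Let $j\ge2b+1$ and $Y'\in\ell^jL$. Write $Y'=\sum t_iY_i$ with $t_i\in\ell^{j-b}\ZZ_\ell$. By the Campbell--Hausdorff formula, the element $\prod\exp(t_iY_i)$ of $U$ is congruent to $\exp Y'$ modulo $\exp(\ell^{j+1}L)$. Successive approximation gives $\exp(\ell^{2b+1}L)\subseteq U$.
\end{proof}

\begin{proposition}\label{lift}
Let $(C,\rho)$ be as in Lemma \ref{reduced}. For each $M\ge2$, there is a collection of $M^{O(1)}$ covers of the curves $C_I$, each $M$-separated and with $\delta\le M^{O(1)}$, with the following property. If $s$ is an exceptional point of degree at most $M$, then, for some $I$, its image in $C_I$ lifts to a $k(s)$-point of a cover in the collection.
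\end{proposition}

\begin{proof}
Let $K$ be a large constant. Let $b_0$ be least with $\ell^{b_0}\ge M$, and put $b_j=K^jb_0$ and $n=b_{f+1}$. Given $s$, put $H=\Pi_s\Pi(n)$ and $U=H\cap G$. An open subgroup of $\Pi$ is generated by $\dim\Pi$ elements, so there are only $M^{O(1)}$ possibilities for $H$. Let $a_i$ be least with $G_i(a_i)\subseteq U$.

We claim that some $a_i$ is at least $b_f$. Otherwise, since $[\Pi:HG]\le M$, the index of $H$ is at most $\ell^{b_0+b_f\dim G}\le\ell^{n-1}$, and so $H$ contains $\Pi(n-1)$. Then $\Pi_s\cap\Pi(n-1)$ generates $\Pi(n-1)$ modulo its Frattini subgroup $\Pi(n)$. Hence $\Pi_s$ is open, a contradiction.

It follows that, for some $0\le j<f$, no $a_i$ lies in $[b_j,b_{j+1})$. The set $I=\{i:a_i\ge b_{j+1}\}$ is non-empty. Let $H_I$ be the image of $H$ in $G_I\times Z$. The image of $s$ in $C_I$ lifts to a $k(s)$-point of $X_{H_I}$, and $U_I=H_I\cap G_I$ is the image of $U$.

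Suppose that $U_I$ contains $G_i(a)$, with $i\in I$. Since $U$ contains $G_{i'}(b_j)$ for $i'\notin I$, taking $\ell^{b_j}$-th powers shows that $U$ contains $G_i(a+b_j)$. Therefore $a\ge b_{j+1}-b_j$, and $\ell^a\ge M^{K-1}$. This shows that $[G_I:U_I]\ge M^{K-1}$. By Lemma \ref{fixed}, it also shows that
\[
\fix_{U_I}(\gamma)\le2\|\gamma\|M^{-(K-1)/c_2}\qquad(\gamma\in\Lambda_I\setminus\{1\}).
\]
For large $K$, Proposition \ref{nef} implies that $X_{H_I}$ is $M$-separated.
\end{proof}

\begin{lemma}\label{rank}
Let $(C,\rho)$ be reduced. Then the rank of $\Pic(X_H)$ is $O([k_H:k]\,\delta)$.
\end{lemma}

\begin{proof}
The group $\Pi$ is pro-$\ell$. So, by (A2) and Grothendieck's specialization theorem for the prime-to-$p$ fundamental group, $\rho$ factors through $\pi_1(\mathcal C)$, where $\mathcal C$ is a smooth model of $C$ over $\mathcal O_k[1/N\ell]$ for some $N$. Let $\pi:\mathcal X\to\mathcal C$ be the finite \'etale cover defined by $H$. The only irreducible $\mathbb F_\ell$-representation of $\Pi$ is the trivial one. Hence $\pi_*\mu_\ell$ is a successive extension of $[\Pi:H]$ copies of $\mu_\ell$. By the Kummer sequence,
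\[
\dim\Pic(\mathcal X)/\ell\le\dim H^2(\mathcal C,\pi_*\mu_\ell)\le[\Pi:H]\dim H^2(\mathcal C,\mu_\ell),
\]
and the last group is finite. Now $\Pic(\mathcal X)$ surjects on to $\Pic(X^\circ)$, and there are $O(\delta)$ cusps. The lemma follows from the Mordell--Weil theorem.
\end{proof}

\section{Heights on the covers}\label{sec:heights}

Until the final proof, $(C,\rho)$ is reduced and $X=X_H$ has $\delta\ge2$. Fix a non-constant function $x$ on $C$. Fix a finite non-empty set $\Sigma\subset\mathbb A^1$ such that $x$ is finite \'etale from an open subset of $C$ on to $\mathbb A^1\setminus\Sigma$. Let $X^*\subset X$ be the inverse image of this subset. For $P\in X^*(\bar k)$, put $h(P)=h(x(P))$.

\begin{lemma}\label{discs}
For $P\in X^*(\bar k)$, there exist radii $0<r_v(P)\le1$ with
\[
\sum_v\log(1/r_v(P))\ll h(P)+\log\delta,
\]
such that $t=x-x(P)$ identifies a neighbourhood of $P$ in the analytic curve $X_{\CC_v}$ with the disc $\{|t|<2^{\epsilon_v}r_v(P)\}$.
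\end{lemma}

\begin{proof}
For archimedean $v$, take $r_v(P)=\frac12\min\{1,\dist_v(x(P),\Sigma)\}$. At the finite places, the statement for $C$ in place of $X$ is Eisenstein's theorem \cite[\S11.4]{BG}, and we may shrink the discs to avoid $\Sigma$. Geometrically, $X^\circ$ is dominated by the cover with group $G/G(a)$, where $\ell^a=\delta$. This is a tower of $a$ elementary abelian $\ell$-covers. A $\mu_\ell$-torsor on a closed disc is given by the $\ell$-th root of a unit. By the binomial series, it is trivial if $v\nmid\ell$. If $v\mid\ell$, it becomes trivial when the radius is multiplied by $|\ell|_v^2$. So it suffices to multiply the radii at places above $\ell$ by $|\ell|_v^{2a}$.
\end{proof}

We use Zhang's admissible metrics \cite{Zh93} on $\omega$ and $\mathcal O(\Delta)$. Let $\mu_v$ be the canonical probability measure and $\lambda_v(P,Q)=-\log\|1_\Delta\|_v$ the Green function. A non-zero section $s$ of an admissible line bundle satisfies
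\begin{equation}\label{jensen}
\log\|s\|_v=\int\log\|s\|_v\,d\mu_v-\sum_{z\in\dv s}\lambda_v(z,\cdot).
\end{equation}
At a finite place, admissible metrics differ from model metrics by functions of the retraction to the reduction graph. This retraction is constant on an open disc. Hence, on an open disc or a product of open discs, these line bundles have frames of constant norm.

Put $b_v=\epsilon_v+\sup(-\lambda_v)\ge0$. The Belyi degree of $X$ is $O(\delta)$. At archimedean places, $b_v\le\pol$ by \cite[Theorem 3.4.5]{Ja}. At a finite place, $b_v$ is at most the total length of the reduction graph. These lengths add up to the stable discriminant, which is at most $\pol$ by \cite[Theorem 1.1.1]{Ja}. Thus
\begin{equation}\label{green}
\sum_vb_v\le\pol.
\end{equation}

Fix a divisor class $\xi$ with $(2g-2)\xi=\omega$. Write $\langle P,Q\rangle$ for the N\'eron--Tate pairing of $P-\xi$ and $Q-\xi$, and $|P|^2=\langle P,P\rangle$. Put $\xi^2=\bar\omega^2/(2g-2)^2\ge0$, and $(P\cdot Q)=\sum_v\lambda_v(P,Q)$ for $P\ne Q$. The Hodge index theorem and the adjunction formula \cite{Zh93} give
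\begin{equation}\label{mumford}
(P\cdot Q)=\frac{|P|^2+|Q|^2}{2g}-\langle P,Q\rangle-\frac{g-1}{g}\xi^2,\qquad h_\omega(P)=\frac{g-1}g\big(|P|^2+\xi^2\big).
\end{equation}

Finally, let $E=H^0(X,\omega)$, with the norms $|\cdot|_v$ given by the stable model and by the $L^2$ metric. Its arithmetic degree is the Faltings height, which is at least $-g\log2\pi$ by a theorem of Bost (see \cite[Theorem 1.1.1]{Ja}). For $\eta\in E$, Cauchy's estimate on the disc about $P$ gives
\begin{equation}\label{cauchy}
|\eta/dt|_v\le|\eta|_v/r_v(P)\qquad\text{on }\{|t|<r_v(P)\}.
\end{equation}

\begin{lemma}\label{local}
Let $P\in X^*(\bar k)$, $r=r_v(P)$, and $e_v=\log(\|dx\|_v(P)/r)$. Then $e_v\ge-O(b_v)$, and every $\eta\in E$ satisfies
\[
\log\sup\|\eta\|_v\le\log(|\eta|_v/r)+O\big(g(|e_v|+b_v)\big).
\]
\end{lemma}

\begin{proof}
The function $w=\lambda_v(P,\cdot)+\log(|t|/r)$ on the disc extends across $P$ with value $e_v$, and its Laplacian is a fixed multiple of $\mu_v$. If $v$ is finite, $w$ is constant, and letting $|t|\to r$ gives $e_v\ge-b_v$. If $v$ is archimedean, then $g\mu_v$ is at most the Bergman form of the disc $\{|t|<2r\}$. So $w$ is harmonic up to $O(1)$ on $\{|t|\le3r/2\}$, and it is at least $-b_v$ on the boundary. This gives the first claim. With Harnack's inequality, it also gives $w\le O(|e_v|+b_v)$ for $|t|\le r$.

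Let $m(z)$ be the mean of $\lambda_v(z,\cdot)$ over the circle $|t|=r$. At a finite place, we use the value at the Gauss point of radius $r'<r$ and let $r'\to r$. By Jensen's formula, up to $O(\epsilon_v)$, the number $m(z)$ equals $w(z)$ if $z$ is inside the circle, and $\lambda_v(P,z)$ otherwise. Since $\lambda_v(P,\cdot)$ is subharmonic away from $P$, the maximum principle gives $m(z)\le O(|e_v|+b_v)$ for all $z$.

Now average \eqref{jensen}, with $s=\eta$, over the circle. The mean of $\log\|dt\|_v$ is at most its value at $P$, because $\bar\omega$ is semipositive, and this value is at most $e_v$. Using \eqref{cauchy}, we obtain the stated bound for $\int\log\|\eta\|_v\,d\mu_v$. By \eqref{jensen} again, $\log\sup\|\eta\|_v$ exceeds this integral by at most $(2g-2)b_v$.
\end{proof}

\begin{lemma}\label{compare}
For $P\in X^*(\bar k)$, we have
\[
|P|^2+\xi^2+\sum_v|e_v|\ll h(P)+\pol\qquad\text{and}\qquad h(P)\le\pol(|P|^2+1).
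\]
\end{lemma}

\begin{proof}
We have $h_\omega(P)+\sum_ve_v=\sum_v\log(1/r_v(P))$. So the first inequality follows from Lemmas \ref{discs} and \ref{local}, \eqref{green}, and \eqref{mumford}.

For the second, fix a M\"obius transform $F$ of $x$ that takes the values $0,\infty,1$ at three fixed rational values of $x$ outside $\Sigma$. The points above these values have bounded $h$. Let $Q$ be one with $F(Q)=1$. The function $\log|F|_v$ differs by a constant from $\sum_{\rm poles}\lambda_v(z,\cdot)-\sum_{\rm zeros}\lambda_v(z,\cdot)$, and we find the constant by evaluating at $Q$. So, if $P$ is not a pole,
\[
\log^+|F(P)|_v\le\sum_{\rm poles}\lambda_v(z,P)+\sum_{\rm zeros}\lambda_v(z,Q)+O(\delta b_v).
\]
Sum over $v$, and use \eqref{green}, \eqref{mumford} and the first inequality.
\end{proof}

Once and for all, we fix a point $P_0\in X^*(\bar k)$ above a fixed rational value of $x$. Then $|P_0|^2$ and $\xi^2$ are at most $\pol$.

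\section{Galois orbits}\label{sec:orbits}

The upper bound below is Mumford's. The lower bound is what prevents the conjugates of a point from cancelling in the Jacobian.

\begin{proposition}\label{pair}
Suppose that $X$ is $M$-separated. For distinct $P,Q\in X(\bar k)$,
\[
-\frac3M\big(|P|^2+|Q|^2\big)-\pol\le\langle P,Q\rangle\le\frac1{2g}\big(|P|^2+|Q|^2\big)+\pol.
\]
\end{proposition}

\begin{proof}
The upper bound follows from \eqref{mumford}, since $(P\cdot Q)\ge-\sum_vb_v$. For the lower bound, it suffices by \eqref{mumford} to prove that
\begin{equation}\label{gcd}
3M(P\cdot Q)\le7\big(h_\omega(P)+h_\omega(Q)\big)+\pol.
\end{equation}

We first find a small basis of $E$. Write $r_v=r_v(P_0)$. Among the Taylor coefficients of $\eta/dt$ at $P_0$ of order at most $2g-2$, choose $g$ that form a basis $a_1,\dots,a_g$ of $E^\vee$. By \eqref{cauchy}, each has norm at most $r_v^{-2g}$. The dual basis $\eta_1,\dots,\eta_g$ therefore satisfies $|\eta_i|_v\le A_v$, where
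\[
A_v=r_v^{-2g^2}/|a_1\wedge\dots\wedge a_g|_v\ge1.
\]
By Bost's bound, $\sum_v\log A_v\le\pol$. Hence, by \eqref{cauchy}, the Taylor coefficients of the $\eta_i/dt$ up to any order $\pol$ have joint height at most $\pol$. By Lemmas \ref{local} and \ref{compare}, we also have $\sum_v\max_i\log^+\sup\|\eta_i\|_v\le\pol$.

The curve $X$ is not hyperelliptic, because the graph of a hyperelliptic involution meets $\omega_1+\omega_2-2\Delta$ negatively. By Max Noether's theorem, the monomials of degree $7$ in the $\eta_i$ span $H^0(X,7\omega)$. So products of two such monomials span $H^0(X\times X,7\omega_1+7\omega_2)$.

Consider the linear combinations of these products that vanish to order $3M$ along $\Delta$. The first non-zero normal derivative of a section, if it has order $j$, is a section of $(14+j)\omega$. So it suffices to impose the vanishing of the Taylor coefficients of $(t_2-t_1)^jt_1^i$ at $(P_0,P_0)$ for $j<3M$ and $i\le(14+3M)(2g-2)$. As $M\le\delta$, this linear system has size and height at most $\pol$. By Cramer's rule, its solutions are spanned by sections $s$ with
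\[
\sum_v\log\sup\|s\|_v\le\pol.
\]

The class $A=2\omega_1+2\omega_2-M\Delta$ is ample. By Reider's theorem \cite{Re}, the class $K_{X\times X}+3A=7\omega_1+7\omega_2-3M\Delta$ is base point free. So one of these sections $s$ is non-zero at $(P,Q)$. The section $s(P,\cdot)$ vanishes to order at least $3M$ at $P$, and \eqref{jensen} gives
\[
\log\|s\|_v(P,Q)\le\log\sup\|s\|_v-3M\lambda_v(P,Q)+14g\,b_v.
\]
Summing over $v$ proves \eqref{gcd}.
\end{proof}

\section{A Vojta inequality for many points}\label{sec:vojta}

For two points of large and very different heights, Vojta's inequality bounds the cosine of their angle by about $g^{-1/2}$. We show that, among $m$ such points, the average cosine is smaller by a further factor $m^{1/2}$.

\begin{theorem}\label{vojta}
There exists $c_3$ with the following property. Let $2\le m\le g/2$, and let $P_1,\dots,P_m\in X^*(\bar k)$ satisfy $|P_1|\ge\delta^{c_3m^2}$ and $|P_{i+1}|\ge\delta^{c_3m}|P_i|$. Then
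\[
\sum_{i<j}\frac{|\langle P_i,P_j\rangle|}{|P_i|\,|P_j|}\le\frac{4m^{3/2}}{g^{1/2}}.
\]
\end{theorem}

We work with $\QQ$-line bundles. Pulling back canonically metrized bundles from the Jacobian $J$ along $P\mapsto P-\xi$, we obtain $\bar\Theta$ on $X$, with height $\frac12|P|^2$ and degree $g$, and $\bar\cP$ on $X^2$, with height $\langle P,Q\rangle$. These are admissible in each variable \cite{Zh93}. Let $\bar F$ be $\mathcal O(P_0)$ with the metric defined by $\lambda_v(P_0,\cdot)$.

Put $q=\lceil(8gm)^{1/2}\rceil$, so that $q\ge4m$. Fix signs $\sigma_{ij}=\pm1$ and positive integers $\alpha_1\ge\dots\ge\alpha_m$. For $S\subseteq\{1,\dots,m\}$ and rational $u\in[1,2]$, define on $X^S$
\[
\bar N_S=\sum_i\alpha_i^2\bar\Theta_i-\frac1q\sum_{i<j}\sigma_{ij}\alpha_i\alpha_j\bar\cP_{ij},\qquad\bar V_S(u)=\bar N_S-(g-u)\sum_i\alpha_i^2\bar F_i,
\]
the sums being over indices in $S$. Since $q\ge4m$, both $\bar N_S$ and $2\sum\alpha_i^2\bar\Theta_i-\bar N_S$ are pullbacks of canonically metrized symmetric ample bundles on $J^S$. So they are ample and arithmetically nef.

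\begin{lemma}\label{volume}
We have $V_S(u)^{|S|}\ge|S|!\,2^{-|S|}\prod_{i\in S}\alpha_i^2$.
\end{lemma}

\begin{proof}
Numerically, $V_S(u)=u\sum\alpha_i^2F_i-q^{-1}\sum\sigma_{ij}\alpha_i\alpha_j\cP_{ij}$, and the class of $\cP$ lies in $H^1\otimes H^1$. In a non-zero monomial of top degree, each index occurs either in one $F_i$ or in two factors $\cP$. The factors $\cP$ therefore form disjoint cycles. The intersection number of a cycle is $\pm2g$, the trace of the identity on $H^1$.

Write $V_S(u)^{|S|}=|S|!\,Z(S)\prod\alpha_i^2$. Then $Z(S)$ is a sum over partitions of $S$ into single vertices and unoriented cycles. A vertex has weight $u$, a cycle of length $2$ has weight $-gq^{-2}$, and a cycle of length $p\ge3$ has weight $\pm2gq^{-p}$.

We show by induction, as for matching polynomials \cite{HL}, that $Z(S)\ge\frac12Z(S\setminus\{i\})>0$ for each $i\in S$. The cycles of length $p$ through $i$ have total absolute weight at most $gq^{-p}m^{p-1}$. By induction, the value of $Z$ on the complement of such a cycle is at most $2^{p-1}Z(S\setminus\{i\})$. Hence
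\[
\frac{Z(S)}{Z(S\setminus\{i\})}\ge u-\sum_{p\ge2}gq^{-p}(2m)^{p-1}\ge1-\frac{4gm}{q^2}\ge\frac12.\qedhere
\]
\end{proof}

We need Evertse's form of Roth's lemma.

\begin{theorem}[cf.\ \cite{Ev}, Theorem 3]\label{roth}
Let $\mathcal F$ be a non-zero polynomial over $\bar\QQ$ in $p\ge2$ variables, with partial degrees at most $d_1,\dots,d_p$. Let $0<\theta\le1$ and $x_1,\dots,x_p\in\bar\QQ$. Suppose that
\[
d_i/d_{i+1}\ge2p^3/\theta\quad\text{and}\quad d_ih(x_i)\ge(3p^3/\theta)^p\Big(h(\mathcal F)+2\sum_jd_j\Big)
\]
for all $i$. Then $\mathcal F$ has a non-zero Taylor coefficient at $(x_1,\dots,x_p)$ whose exponent $T$ satisfies $\sum T_i/d_i<\theta$.
\end{theorem}

\begin{lemma}\label{ineq}
There exists $c_4$ with the following property. Suppose that $\alpha_i\ge\delta^{c_4m}\alpha_{i+1}$ for all $i$, that $|S|\geq2$, and that $\vol V_S(u)\ge V_S(u)^{|S|}$. Put $\alpha=\max_{i\in S}\alpha_i$. If $Q_i\in X^*(\bar k)$ satisfy $\alpha_i|Q_i|\ge\delta^{c_4m^2}\alpha$ for $i\in S$, then
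\[
\frac1q\sum_{i<j}\sigma_{ij}\alpha_i\alpha_j\langle Q_i,Q_j\rangle\le\frac{u+1/2m}{2g}\sum_i\alpha_i^2|Q_i|^2.
\]
\end{lemma}

\begin{proof}
Write $N=N_S$ and $V=V_S(u)$. Let $n$ be large and divisible.

\emph{Leading coefficients.} Let $s$ be a section of $n\bar N$ or of $n\bar V$, and let $R=(R_i)$ be a point of $(X^*)^S$. Let $T$ be an exponent in the coordinates $x-x(R_i)$ such that the Taylor coefficients of $s$ with exponents $T'\le T$, $T'\neq T$, all vanish. The coefficient $\partial^Ts$ is then a well-defined element of the fibre at $R$, and
\begin{equation}\label{leading}
\log\|\partial^Ts\|_v\le\log\sup\|s\|_v+\sum_iT_i\log(1/r_v(R_i))+O(\epsilon_vnm\alpha^2).
\end{equation}
This is Cauchy's estimate on the polydisc. At a finite place, we apply it in a frame of constant norm. At an archimedean place, the curvature has a potential which is a Hermitian form of norm $O(n\alpha^2)$ in the integrals, from the $R_i$, of an orthonormal basis of $E$. By \eqref{cauchy}, each of these vectors of integrals has length at most $1$. So there is a frame whose logarithmic norm is $O(nm\alpha^2)$.

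\emph{A small section.} Give $W=H^0(nN)$ its supremum norms. We may replace the archimedean norms by Hermitian ones, at a cost $O(\log n)$. By the arithmetic Hilbert--Samuel theorem \cite[\S1]{Zh95}, the arithmetic degree of $W$ is at least $-o(n)\dim W$. The subspace $W'=H^0(nV)$ consists of the sections vanishing to order at least $n(g-u)\alpha_i^2$ along each $F_i$. We have $\vol N\le|S|!\,(2g)^{|S|}\prod\alpha_i^2$, so Lemma \ref{volume} gives $\dim W'\ge\delta^{-O(m)}\dim W$.

We pass from $W$ to $W'$ one dimension at a time, treating the indices $i\in S$ in turn. For the index $i$, order the Taylor exponents at $(P_0,\dots,P_0)$ lexicographically, with the $i$-th coordinate first. Take the least exponent $T$ that occurs in the current subspace. If $T_i<n(g-u)\alpha_i^2$, pass to the kernel of $\partial^T$ and repeat. A leading exponent satisfies $T_j\le ng\alpha_j^2$ for all $j$, since this is the degree of $nN$ in the $j$-th variable. By \eqref{leading}, each successive quotient has arithmetic degree at most $n\pol\alpha^2$. So $W'$ has arithmetic degree at least $-n\delta^{O(m)}\alpha^2\dim W'$. By Minkowski's theorem, there is a non-zero $s\in W'$ with
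\begin{equation}\label{smallsec}
\sum_v\log\sup\|s\|_v\le n\delta^{O(m)}\alpha^2.
\end{equation}
This is for the metric of $n\bar N$. Applying \eqref{jensen} in each variable, we see that passing to the metric of $n\bar V$ increases $\log\sup\|s\|_v$ by at most $\sum_ing\alpha_i^2b_v$. So \eqref{smallsec} holds for that metric too.

\emph{The index.} Let $e\ll\delta$ be the degree of $x$ on $X$. Push the divisor of $s$, as a section of $nN$, forward to $(\mathbb P^1)^S$. It is defined by a polynomial $\mathcal F$ of multidegree $d_i=ng\alpha_i^2e^{|S|-1}$. Let $\bar H$ be the pullback to $X$ of $\mathcal O(1)$ with the Weil metric. The sum over $v$ of the logarithmic Gauss norms and Mahler measures of $\mathcal F$ is the height of $\dv s$ with respect to the $\bar H_i$, namely
\[
n\bar N\cdot\prod_i\bar H_i+\sum_v\int\log\|s\|_v\prod_ic_1(\bar H_i).
\]
By nefness, the first term is at most $2n\sum\alpha_i^2e^{|S|-1}\,\bar\Theta\cdot\bar H$. Moreover $2\bar\Theta\cdot\bar H\le(\bar\Theta+\bar H)^2\le\pol$. The last bound follows from Zhang's inequality \cite[Theorem 1.10]{Zh95} and from Lemma \ref{compare}, applied to the points above roots of unity. Hence $h(\mathcal F)\le n\delta^{O(m)}\alpha^2$.

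Let $\theta=\delta^{-Km}$, with $K$ a large constant. If $c_4$ is large in terms of $K$, then $h(Q_i)\gg|Q_i|^2$ by Lemma \ref{compare}, and Theorem \ref{roth} applies at $(x(Q_i))$. Locally, $s$ divides the pullback of $\mathcal F$. So $s$ has a non-zero coefficient $\partial^Ts$ at $Q=(Q_i)$, with $T$ minimal and $T_i\le\theta d_i$.

\emph{Conclusion.} Sum \eqref{leading} over $v$, for the metric of $n\bar V$. By \eqref{smallsec} and Lemmas \ref{discs} and \ref{compare},
\[
h_{\bar V}(Q)\ge-\delta^{O(m)}\alpha^2-\theta\delta^{O(m)}\sum_i\alpha_i^2|Q_i|^2\ge-\frac1{8gm}\sum_i\alpha_i^2|Q_i|^2.
\]
On the other hand, $(P_0\cdot Q_i)=|Q_i|^2/2g+O(\pol|Q_i|)$ by \eqref{mumford}. Therefore
\[
h_{\bar V}(Q)\le\Big(\frac u{2g}+\frac1{8gm}\Big)\sum_i\alpha_i^2|Q_i|^2-\frac1q\sum_{i<j}\sigma_{ij}\alpha_i\alpha_j\langle Q_i,Q_j\rangle.
\]
The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vojta}]
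Take $c_3=c_4+1$. Let $\sigma_{ij}$ be the sign of $\langle P_i,P_j\rangle$, and let $\alpha_i=\lfloor L/|P_i|\rfloor$ with $L$ large. We show by induction on $|S|$ that $V_S(1+|S|/m)$ is nef. This is clear for $|S|=1$.

Let $|S|\ge2$, put $u=1+|S|/m-1/2m$, and choose $i\in S$. The restriction of $V_S(u)$ to a fibre of the $i$-th projection is numerically $V_{S\setminus\{i\}}(u)$, which is ample by induction. So $A=V_S(u)+bF_i$ is ample for large $b$. Since $F_i^2$ is numerically trivial, Siu's inequality \cite[Theorem 2.2.15]{La} gives
\[
\vol V_S(u)\ge A^{|S|}-|S|\,b\,A^{|S|-1}\cdot F_i=V_S(u)^{|S|}.
\]
Thus Lemma \ref{ineq} applies. Let $\Gamma\subset X^S$ be an irreducible curve over $\bar k$. If one of its projections is constant, then $V_S(1+|S|/m)\cdot\Gamma\ge0$ by induction. Otherwise, the points of $\Gamma$ of sufficiently large height satisfy the hypothesis of Lemma \ref{ineq}. Heights on $\Gamma$ are asymptotically proportional to degrees, so the lemma gives $V_S(u+1/2m)\cdot\Gamma\ge0$ in the limit. This completes the induction.

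In particular, Lemma \ref{ineq} applies with $S=\{1,\dots,m\}$, $u=2-1/2m$ and $Q_i=P_i$. Dividing by $L^2$ and letting $L\to\infty$, we find that the sum in the theorem is at most $qm/g\le4m^{3/2}g^{-1/2}$.
\end{proof}

\section{Main results (part 1): Points of large height}\label{sec:large}

We use two standard facts about points on a sphere (cf.\ \cite{We,DGS}).

\begin{lemma}\label{sphere}
Let $w_1,\dots,w_n$ be unit vectors in $\RR^r$, and put $t_{ij}=\langle w_i,w_j\rangle$.
\begin{enumerate}
\item[\rm(1)] We have $\sum_{i,j}t_{ij}^2\ge n^2/r$.
\item[\rm(2)] If $t_{ij}\le a$ for $i\ne j$, where $ar\ge1$ and $2a^2r\le1$, then $n\le8ar^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Gram matrix has trace $n$ and rank at most $r$, which gives (1). For (2), put $b=1/ar\in[2a,1]$, and sum the polynomial
\[
(t-a)(t+b)^2=t^3+(2b-a)t^2+b(b-2a)t-ab^2
\]
over all the $t_{ij}$. The sum is at most $4n$. The sums of the $t_{ij}$ and of the $t_{ij}^3$ are non-negative, being squared norms of $\sum w_i$ and $\sum w_i^{\otimes3}$. So, by (1), the sum is at least $n^2(b-a)/r\ge n^2b/2r$.
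\end{proof}

\begin{proposition}\label{large}
There exists $c_5$ with the following property. Let $D\ge2$, and suppose that $[k_H:k]\le D$ and that $X$ is $M$-separated with $M\ge D^{c_5}$. Then at most $\pol$ points $P\in X^*(\bar k)$ of degree at most $D$ over $k_H$ have $h(P)\ge\delta^{c_5}$.
\end{proposition}

\begin{proof}
Let $P$ be such a point, of degree $d$. By Lemma \ref{compare}, we can make $|P|^2$ exceed any fixed power of $\delta$ by enlarging $c_5$. Let $z_P$ be the sum of $P'-\xi$ over the conjugates $P'$ of $P$ over $k_H$. It lies in $J(k_H)\otimes\RR$. By Lemma \ref{rank}, this Euclidean space embeds in $\RR^r$ for some $r$ with $g\le r\ll Dg$. By Proposition \ref{pair},
\[
|z_P|^2\ge d|P|^2-d^2\big(6|P|^2/M+\pol\big)\ge d|P|^2/2.
\]
Put $w_P=z_P/|z_P|$. If $Q$ is another such point, it follows that
\begin{equation}\label{average}
\langle w_P,w_Q\rangle=\kappa\cdot\mathop{\rm average}_{P',Q'}\frac{\langle P',Q'\rangle}{|P|\,|Q|},\qquad\text{with }0<\kappa\le2D.
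\end{equation}

Divide the possible values of $|P|^2$ into dyadic intervals. Suppose that $P$ and $Q$ are not conjugate and lie in the same interval. By Proposition \ref{pair} and \eqref{average}, $\langle w_P,w_Q\rangle\le6D/g$. Since $g>D^{c_5}$, Lemma \ref{sphere} (2) applies with $a=6D/g$. So each interval contains at most $\pol$ Galois orbits.

It remains to bound the number of occupied intervals. Let $m=KD^6$, with $K$ a large constant. We may assume that $m\le g/2$. Choose one point in each occupied interval. Discard those with $|P|<\delta^{c_3m^2}$, of which there are at most $\pol$. From the rest, keep a proportion $\delta^{-O(1)}$ so that consecutive values of $|P|$ have ratio at least $\delta^{c_3m}$. Let $n$ points remain, and let $t_{ij}$ be the inner products of their vectors $w_P$. We may assume that $n\ge m$.

Apply Theorem \ref{vojta} to any $m$ of these points, for every choice of conjugates, and average. By \eqref{average}, the sum of the $|t_{ij}|$ over the pairs among these $m$ points is at most $8Dm^{3/2}g^{-1/2}$. Hence the average of $|t_{ij}|$ over all pairs $i\ne j$ is $O(D(gm)^{-1/2})$. Applying the theorem to two points gives $|t_{ij}|\ll Dg^{-1/2}$ for each pair. So the average of $t_{ij}^2$ over $i\ne j$ is
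\[
O\big(D^2g^{-1}m^{-1/2}\big)=O\big(K^{-1/2}(Dg)^{-1}\big),
\]
which is at most $1/2r$ for large $K$. Lemma \ref{sphere} (1) now gives $n^2/r\le n+n^2/2r$. Thus $n\le2r\le\pol$.
\end{proof}

\section{Main results (part 2): Points of small height}\label{sec:small}

\begin{proposition}\label{small}
There exists $c_6$ with the following property. Let $D,T\ge2$, and suppose that $[k_H:k]\le D$ and $\delta\ge(DT)^{c_6}$. Then at most $\pol$ points $P\in X^*(\bar k)$ of degree at most $D$ over $k_H$ have $h(P)\le T$.
\end{proposition}

\begin{proof}
Fix an embedding $\bar k\subset\CC$. By Liouville's inequality, $|x(P)|$ and $1/\dist(x(P),\Sigma)$ are at most $\exp(O(D^2T))$. This region of $\CC$ is covered by $O(D^2T)$ discs, each of whose radius $\varrho$ is one tenth of the distance from its centre to $\Sigma$. Each disc has $O(\delta)$ lifts to $X$. It therefore suffices to show that no lifted disc contains $2g-1$ pairwise non-conjugate points $P_1,\dots,P_{2g-1}$ as in the statement.

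Suppose that one does. A point $Q\in X^*$ defines the functional $\eta\mapsto(\eta/dx)(Q)$ on $E$. Choose successively subsets $S_j$ of the set of conjugates of $P_j$, such that the functionals of $S_1\cup\dots\cup S_j$ form a basis for the span of the functionals of all conjugates of $P_1,\dots,P_j$. A non-zero differential has only $2g-2$ zeros, so $\sum|S_j|=g$. Since $|S_j|\le D$,
\begin{equation}\label{greedy}
\sum_j(j-1)|S_j|\ge g^2/2D-g.
\end{equation}
Let $w$ be the exterior product of the chosen functionals. It is defined over a finite Galois extension $K$ of $k_H$, and the arithmetic degree of $E$ is $\sum_v\log|w|_v$. By \eqref{cauchy}, $|w|_v\le\prod_Qr_v(Q)^{-1}$, the product being over the chosen points.

We improve this at the complex embedding given by $\sigma\in\Gal(K/k_H)$. There, $|w|_v$ is the product of the norms of the functionals, each restricted to the common kernel of its predecessors. Suppose that $Q\in S_j$ and $\sigma Q=P_j$. A differential $\eta$ of norm $1$ in that kernel vanishes at $P_1,\dots,P_{j-1}$. On the concentric disc of radius $5\varrho$, we have $|\eta/dx|\ll1/\varrho\ll1/r_v(Q)$. Dividing by these $j-1$ zeros and using the maximum principle, we gain a factor $O(2^{-j})$ at $P_j$.

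These embeddings have total weight $1/[k_H:\QQ]\gg1/D$. For each $Q\in S_j$, a proportion at least $1/D$ of them satisfy $\sigma Q=P_j$. So, by Bost's bound, Lemma \ref{discs} and \eqref{greedy},
\[
-g\log2\pi\le O\big(g(T+\log\delta)\big)-c\,g^2/D^3
\]
for a constant $c>0$. Thus $\delta\ll D^3(T+\log\delta)$, which is false for large $c_6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $(C,\rho)$ is as in Lemma \ref{reduced}. We discard the finitely many points whose image in some $C_I$ is outside the open set fixed in Section \ref{sec:heights}. The maps $C\to C_I$ have bounded fibres. The heights that they induce on $C$ are bounded linearly in terms of one another. If a cover $X_H$ has a point over a field of degree at most $D$ over $k$, then $[k_H:k]\le D$. We may take $c_5$ and $c_6$ to be positive integers that are valid for all $I$.

Apply Proposition \ref{lift} with $M=D^{c_5}$, and apply Proposition \ref{large} to each of the resulting $D^{O(1)}$ covers. We obtain an integer $T=D^{O(1)}$ such that, apart from $D^{O(1)}$ points, every exceptional point of degree at most $D$ has height at most $T$ on every $C_I$.

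Now apply Proposition \ref{lift} again, with $M=(DT)^{c_6}$. The remaining points lift to $D^{O(1)}$ covers with $(DT)^{c_6}\le\delta\le D^{O(1)}$. By Proposition \ref{small}, each cover accounts for $D^{O(1)}$ of them.
\end{proof}

\section{A brief note on the remaining points}

The proof of Proposition \ref{large} compares exceptional points with one another. It counts the points whose height exceeds a fixed power of their degree, but it does not bound the height of any one of them. The situation resembles that of the Siegel--Tatuzawa theorem, in which a lower bound for class numbers is obtained apart from an exception that the argument cannot locate. The known cases of Conjecture \ref{LGO} for curves rest on height bounds that hold for every point. We do not obtain such a bound here.

\end{document}
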